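\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\Ap}{\mathbb{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\hG}{\widehat{G}}
\newcommand{\hT}{\widehat{T}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\ff}{\mathfrak{f}}
\newcommand{\Fr}{\mathrm{Fr}}
\newcommand{\aff}{\mathrm{aff}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\Ind}{\operatorname{Ind}}
\newcommand{\Int}{\operatorname{Int}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\EP}{\operatorname{EP}}
\newcommand{\Sq}{\operatorname{Sq}}
\newcommand{\sq}{\operatorname{sq}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
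\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}
\newtheorem{observation}[theorem]{Observation}

\begin{document}
\title{Involution Modules for Affine Weyl Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The multiplicity of every discrete series representation of an affine
Hecke algebra in the module spanned by involutions is determined. It is
obtained by counting square roots in the Langlands dual group. This proves
Prasad's multiplicity formula, for unramified quadratic extensions, for all
Iwahori-spherical discrete series of split almost simple $p$-adic groups.
\end{abstract}

\section{Introduction}\label{s.intro}

A {\em Gelfand model} of a group is a representation in which each
irreducible representation occurs once~\cite{BGG}. For the symmetric group,
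conjugation of involutions, corrected by a sign, gives such a
model~\cite{IRS, APR1}. Adin, Postnikov and Roichman~\cite{APR2} extended
this to $\ZZ_r\wr S_n$ by means of a Frobenius--Schur count of square roots.
They asked for a version for affine Weyl groups, and for deformations to
Hecke algebras. For later work on finite reflection groups see, e.g.,
\cite{Ca, Zh}.

The sign rule makes sense in any Coxeter group. The resulting module is in
general not multiplicity-free, and the problem becomes to find its
multiplicities. For finite Weyl groups this was done by Kottwitz~\cite{Ko}.
Lusztig and Vogan~\cite{LV} deformed the module to the Hecke algebra, and
Lusztig~\cite{L4} extended the deformation to all Coxeter groups. In this
paper we find the multiplicities of the discrete series for all affine Weyl
groups, by a uniform argument. They are governed by the square roots of a
semisimple element of the dual group; see Theorem~\ref{t.main} below.

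\medskip

The affine problem has an arithmetic meaning. Let $E/F$ be a quadratic
extension of $p$-adic fields and $H$ a reductive group over $F$.
Prasad~\cite{Pr} conjectured a formula for the dimension of the space of
$H(F)$-invariant linear forms on a representation of $H(E)$, in terms of
extensions of its Langlands parameter from $E$ to $F$. For general $H$,
Beuzart-Plessis~\cite{BP} expressed this dimension, for a discrete series,
as an integral of the character, and proved the prediction for the Steinberg
representation; see also~\cite{Br1}. For $E/F$ unramified and $H$ split and
simply connected, Broussous~\cite{Br2} gave a criterion for the existence of
an invariant form on an Iwahori-spherical discrete series, and settled the
case of one-dimensional Hecke modules. Theorem~\ref{t.main} gives Prasad's
formula for all Iwahori-spherical discrete series, including those of the
exceptional groups (Corollary~\ref{t.prasad}). We know of no earlier proof.

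\medskip

The results are stated in Subsection~\ref{s.main}, and the facts that we quote
are collected in Section~\ref{s.prelim}. Section~\ref{s.formula} states
an Euler characteristic formula for the affine Weyl group itself
(Theorem~\ref{t.EP}). It is proved in Section~\ref{s.proof-EP}, by
counting points over finite fields. A vanishing theorem on the Bruhat--Tits
building (Theorem~\ref{t.vanish}) is proved in Section~\ref{s.vanish}.
The two are combined in Section~\ref{s.proof-main}. Examples and open
problems appear in Section~\ref{s.final}.

\subsection{Main Result}\label{s.main}

Let $\Phi$ be an irreducible reduced root system with Weyl group $W_0$, and
let $X$ be a lattice between its coroot and coweight lattices. Put
$$
W:=X\rtimes W_0=W_\aff\rtimes\Omega ,
$$
where $W_\aff$ is the affine Weyl group, with simple reflections $S$, and
$\Omega$ consists of the elements of length zero. Fix a diagram automorphism
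$*$ of $\Phi$, of order $1$ or $2$, which preserves $X$, and let
$$
\cI:=\{w\in W\,|\,w^*=w^{-1}\}.
$$
If $*$ is trivial and $X$ is the coroot lattice then $\cI$ is the set of
involutions of $W_\aff$, including the identity. For $v>0$ let $\cH_v$ be
the Hecke algebra of $W$ over $\CC$, with $(T_s+1)(T_s-v^2)=0$.

\begin{defn}{\rm \cite{LV, L4}}\label{d.module}
The {\em involution module} $M_v$ of $\cH_v$ has a basis
$\{C_w\,|\,w\in\cI\}$, with
$$
T_sC_w:=\begin{cases}
vC_w+(v+1)C_{sw},&\text{if } sw=ws^*>w;\\
(v^2-v-1)C_w+(v^2-v)C_{sw},&\text{if } sw=ws^*<w;\\
C_{sws^*},&\text{if } sw\ne ws^*,\ sw>w;\\
(v^2-1)C_w+v^2C_{sws^*},&\text{if } sw\ne ws^*,\ sw<w
\end{cases}
$$
for $s\in S$, and $T_\omega C_w:=C_{\omega w(\omega^*)^{-1}}$ for
$\omega\in\Omega$.
\end{defn}

Let $\hG$ be the complex semisimple group with maximal torus
$\hT:=\Hom(X,\CC^\times)$ and with $\Phi$ as its set of coroots. Fix a
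pinning, and let $w_0$ be the longest element of $W_0$. Form the group
$\hG\rtimes\langle c\rangle$, where $c$ has order $2$ and acts by the
pinned (possibly trivial) automorphism that induces $-w_0*$ on $X$. The
element
$$
z:=\prod_{\alpha>0}\alpha(-1)
$$
is central and $z^2=1$. It is trivial if $W=W_\aff$.

A {\em discrete parameter} is a triple $(t,\varphi,\rho)$. Here
$\varphi:SL_2(\CC)\to\hG$ is a homomorphism, $t\in\hG$ commutes with its
image, the centralizer $A:=Z_{\hG}(t,\varphi)$ is finite, and $\rho$ is an
irreducible representation of $A$ which occurs in the cohomology of the
corresponding Springer fiber. For $q>1$ these triples, up to conjugacy, index
the discrete series $V(t,\varphi,\rho)$ of $\cH_q$; see
Proposition~\ref{t.KL}.

\begin{defn}
Let
$$
\Sq(t,\varphi):=\{g\in\hG c\,|\,g^2=tz,\ g \text{ commutes with the image of }\varphi\}.
$$
This finite set is either empty or contained in a coset of $A$, and $A$ acts
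on it by conjugation.
\end{defn}

\begin{theorem}\label{t.main}
For every prime power $q$ and every discrete parameter $(t,\varphi,\rho)$,
$$
\dim\Hom_{\cH_q}\bigl(M_q,V(t,\varphi,\rho)\bigr)
=\dim\Hom_A\bigl(\CC[\Sq(t,\varphi)],\rho\bigr).
$$
\end{theorem}

Now let $F$ be a non-archimedean local field and $E$ its unramified quadratic
extension. Let $H$ be a quasi-split, absolutely almost simple group over
$F$ which splits over $E$, and let $G:=H(E)$. Its cocharacter lattice and the
action of $\mathrm{Gal}(E/F)$ provide $X$ and $*$, and every pair $(X,*)$
arises in this way. Each $\beta\in H^1(\mathrm{Gal}(E/F),G)$ defines an
$F$-form of $H$, whose group of $F$-points is a subgroup $H_\beta$ of $G$.
Let $\chi$ be the unramified character of $G$ attached to $z$. Its
restriction to $H_\beta$ is the quadratic character of~\cite{Pr}.

\begin{corollary}\label{t.prasad}
Let $\pi$ be an Iwahori-spherical discrete series of $G$, with parameter
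$(t,\varphi,\rho)$. Then
$$
\sum_\beta\dim\Hom_{H_\beta}(\pi,\chi)=\sum_{g}\dim\rho^{Z_A(g)},
$$
where $g$ runs over the $A$-conjugacy classes of elements of $\hG c$ which
commute with the image of $\varphi$ and satisfy $g^2=t$.
\end{corollary}

\begin{remark}\rm
The elements $g$ are the values at Frobenius of the extensions of the
parameter of $\pi$ to the Weil--Deligne group of $F$, with values in the
$L$-group of Prasad's group $H^{\rm op}$. Thus the corollary is the
multiplicity formula predicted in~\cite{Pr}. If $H$ is simply connected then
$\chi=1$ and there is only one $\beta$, so the left-hand side is
$\dim\Hom_{H(F)}(\pi,\CC)$.
\end{remark}

\section{Preliminaries and Notation}\label{s.prelim}

The group $W$ and the automorphism $*$ act on $\Ap:=X\otimes\RR$. For
$w\in\cI$ the composite $w*$ is an affine involution of $\Ap$. Denote its
fixed space by $\Ap^w$. If $sw=ws^*>w$ then $\dim\Ap^{sw}=\dim\Ap^w-1$.
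Setting $v=1$ in Definition~\ref{d.module} therefore gives

\begin{observation}\label{t.gr}
The $W$-module $M_1$ is filtered by the spans of
$\{C_w\,|\,\dim\Ap^w\le k\}$. In the associated graded module $M^\circ$,
$$
s\,C_w=\begin{cases}
-C_w,&\text{if } sw=ws^*<w;\\
C_{sws^*},&\text{otherwise.}
\end{cases}
$$
\end{observation}

This is the sign rule of~\cite{APR1, APR2}.

\medskip

Given $(t,\varphi,\rho)$ we may assume that $t\in\hT$. Put
$u:=\varphi\bigl(\begin{smallmatrix}1&1\\0&1\end{smallmatrix}\bigr)$ and
$Z:=Z_{\hG}(t)$. Let $W_t$ be the stabilizer of $t$ in $W_0$. The group
$\Pi:=Z/Z^\circ$ is abelian, and is the quotient of $W_t$ by the Weyl group
of $Z^\circ$. Let $\cB_t$ be the variety of Borel subgroups $B\ni t$ of
$\hG$ such that the image of $t$ in $B/[B,B]=\hT$ is $t$ itself. It is a
disjoint union of copies of the flag variety of $Z^\circ$, permuted simply
transitively by $\Pi$. The cohomology of the fixed point set $\cB_t^u$ lies
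in even degrees, and carries commuting actions of $A$ and (by Springer theory) of
$W_t$. We normalize the latter so that $W_t$ acts on $H^0(\cB_t^u)$ by
permutations. Put
$$
U^{2i}:=\Hom_A(\rho,H^{2i}(\cB_t^u)),\qquad U:=\bigoplus_iU^{2i}.
$$
The condition on $\rho$ in a discrete parameter is $U\ne0$. Let $\det$ be the
character of $W$ which is trivial on $X$ and is the sign character on $W_0$.

\begin{proposition}{\rm (Kazhdan--Lusztig~\cite{KL}, Reeder~\cite{R2}; see
also \cite{Ka, R1, ABPS})}\label{t.KL}
For $q>1$ the discrete series of $\cH_q$ are indexed by the conjugacy classes
of discrete parameters. The module $V(t,\varphi,\rho)$ is the member $v=q$ of
a continuous family $V_v$ $(v\ge1)$ of finite dimensional $\cH_v$-modules,
such that $V_1$ has the same composition factors as
$$
\det\otimes\Ind_{X\rtimes W_t}^{W}(t\otimes U).
$$
\end{proposition}

Here $t$ is viewed as a character of $X$. The Steinberg module corresponds to
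$t=1$ and $u$ regular.

\medskip

Let $L$ be a connected reductive group over $\FF_r$, of large
characteristic, with Frobenius map $\Fr$ and Weyl group $W_L$. Let
$\epsilon_L:=(-1)^{\FF_r\text{-rank of }L}$. For $x\in W_L$ let $T_x$ be an
$\Fr$-stable maximal torus of type $x$, and let $Q_x$ be its Green function.
For functions on the unipotent elements of $L^\Fr$ put
$\langle f,f'\rangle:=|L^\Fr|^{-1}\sum_yf(y)\overline{f'(y)}$. The following
facts are standard~\cite{DL, L1, L2}.
\begin{itemize}
\item[(G1)] If $f'$ is in the span of the Green functions then, for all $f$,
$$
\langle f,f'\rangle=\frac1{|W_L|}\sum_{x\in W_L}|T_x^\Fr|\,
\langle f,Q_x\rangle\langle Q_x,f'\rangle .
$$
\item[(G2)] $Q_x(y)$ is the trace of $x\Fr$ on the cohomology of the Springer
fiber of $y$.
\item[(G3)] Consider an $\Fr$-stable equivariant local system on a union of
unipotent classes, all of whose simple summands occur in the cohomology of
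Springer fibers. Its trace function, extended by zero, is in the span of the
Green functions.
\end{itemize}

\begin{proposition}{\rm (Lusztig~\cite[Theorem 3.4]{L3})}\label{t.lusztig}
Let $\vartheta$ be an automorphism of $L$ over $\FF_r$ with $\vartheta^2=1$.
Then
$$
\sum_{y\in L^\Fr\text{ unipotent},\ \vartheta(y)=y}Q_x(y)
=\frac1{|T_x^\Fr|}\sum_h\epsilon_{T_x}\epsilon_{L(h)} .
$$
Here $h$ runs over the elements of $L^\Fr$ for which $T':=h^{-1}T_xh$ is
$\vartheta$-stable, and $L(h)$ is the centralizer in $L$ of the identity
component of $(T')^\vartheta$.
\end{proposition}

\section{A Multiplicity Formula}\label{s.formula}

Representations of the infinite group $W$ are not semisimple. For a finitely
generated $W$-module $N$ and a finite dimensional $W$-module $V$ put
$$
\EP(N,V):=\sum_i(-1)^i\dim\Ext^i_W(N,V).
$$
This depends only on the composition factors of $V$.

\begin{theorem}\label{t.EP}
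For every discrete parameter $(t,\varphi,\rho)$,
$$
\EP(M^\circ,V_1)=\dim\Hom_A\bigl(\CC[\Sq(t,\varphi)],\rho\bigr).
$$
\end{theorem}

The proof has two steps. First, $M^\circ$ is identified with a module of
functions on which $X$ acts through the squaring map of $\hG c$. The
parametrization used for this is that of Adams and du Cloux~\cite{AdC} for
real groups. Then $\EP$ is recognized as the value at $r=1$ of a point count
over $\FF_r$. The idea of specializing Green function identities in this way
comes from Reeder~\cite{R1}.

\section{Proof of Theorem~\ref{t.EP}}\label{s.proof-EP}

\subsection{The Module $M^\circ$ and the Squaring Map}

Let $\Theta$ be the set of automorphisms $\theta$ of $X$ which lie in
$W_0c=-W_0*$ and satisfy $\theta^2=1$. For $w\in\cI$ the map $w*$ has the
form $\xi\mapsto\lambda-\theta\xi$, with $\theta\in\Theta$ and
$\lambda\in X^\theta$. This identifies $\cI$ with the set of such pairs
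$(\theta,\lambda)$.

\begin{lemma}\label{t.basis}
$M^\circ$ has a basis $\{C_{\theta,\lambda}\}$ such that
$\mu\,C_{\theta,\lambda}=C_{\theta,\lambda+\mu+\theta\mu}$ for $\mu\in X$,
and such that, for each simple reflection $s=s_\alpha\in W_0$,
$$
s\,C_{\theta,\lambda}=\begin{cases}
-(-1)^{\langle\alpha,\lambda\rangle}C_{\theta,s\lambda},&\text{if }\theta\alpha=\alpha;\\
C_{s\theta s,s\lambda},&\text{otherwise.}
\end{cases}
$$
\end{lemma}

\begin{proof}
For a root or affine root $a$, let $o(a)$ be the line with generators $[a]$
and $[-a]=-[a]$. For $w\in\cI$ let $L_w$ be the tensor product of the lines
$o(a)$ over the pairs $\{a,-a\}$ of affine roots negated by $w*$. The group
$W$ acts on $\bigoplus_wL_w$. Take as generator of $L_w$ the product of the
$[a]$ with $a$ positive. A simple reflection $s$ changes the sign of only its
own positive affine root, and that root is negated by $w*$ exactly when
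$sw=ws^*<w$. Thus $\bigoplus_wL_w\cong M^\circ$.

The affine root $\alpha+k$ is negated by $\xi\mapsto\lambda-\theta\xi$ exactly
when $\theta\alpha=\alpha$ and $\langle\alpha,\lambda\rangle=-2k$. Let
$C_{\theta,\lambda}$ be the product of the corresponding $[\alpha+k]$ with
$\alpha>0$. The formulas follow.
\end{proof}

For $\theta\in\Theta$ let $\cT_\theta$ be the set of $\hT$-conjugacy classes
of elements of $\hG c$ which normalize $\hT$ and induce $\theta$. It is a
principal homogeneous space for the torus $\hT/(1-\theta)\hT$, whose
character group is $X^\theta$. The group $W_0$ acts on
$\cT:=\bigsqcup_\theta\cT_\theta$ by conjugation, and
$$
\sq:\cT\to\hT,\qquad \sq(g):=g^2z,
$$
is $W_0$-equivariant.

Let $n_y\in\hG$ be the Tits lift of $y\in W_0$, and put
$m_\alpha:=\alpha(-1)$ and $h_0:=\prod_{\alpha>0}\alpha(\sqrt{-1})$. For a
simple reflection $s=s_\alpha$ we have $n_s^2=m_\alpha$ and
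$n_sh_0n_s^{-1}=h_0m_\alpha$. Also, $h_0$ commutes with $c$, and $h_0^2=z$.
For $\theta=yc$ define
$$
g_\theta:=h_0\,n_y\,c .
$$

\begin{lemma}\label{t.tits}
Let $\theta\in\Theta$ and let $s=s_\alpha\in W_0$ be a simple reflection.
\begin{enumerate}
\item $n_sg_\theta n_s^{-1}$ is $\hT$-conjugate to $m_\alpha g_\theta$ if
$\theta\alpha=\alpha$, and to $g_{s\theta s}$ otherwise.
\item $g_\theta^2=z$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $s':=csc^{-1}$. If $\theta\alpha=\pm\alpha$ then $sy=ys'$, so $n_s$
commutes with $n_yc$ and $n_sg_\theta n_s^{-1}=m_\alpha g_\theta$. If
$\theta\alpha=-\alpha$, this is the conjugate of $g_\theta$ by
$\alpha(\sqrt{-1})$. If $\theta\alpha\ne\pm\alpha$ then
$\ell(sys')=\ell(y)\pm2$, and by symmetry we may assume that the sign is $+$.
Then $n_{sys'}=n_sn_yn_{s'}$, and so
$n_sg_\theta n_s^{-1}=m_\alpha g_{s\theta s}m_\alpha^{-1}$. This proves (1).

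For (2) use induction on $\ell(y)$, starting from $g_c^2=h_0^2=z$. By the
above, $g_{s\theta s}$ is conjugate to $g_\theta$ when
$\theta\alpha\ne\pm\alpha$. It remains to pass from $\theta$ to $s\theta$
when $\theta\alpha=\alpha$. In this case $g_{s\theta}=n_s^{-1}g_\theta$ and
$g_\theta n_sg_\theta^{-1}=n_s^{-1}$, so $g_{s\theta}^2=g_\theta^2$.
\end{proof}

In particular $\sq(hg_\theta)=h\,\theta(h)$ for $h\in\hT$. Thus $\sq$ is a
finite unramified covering of the subtorus $(\hT^\theta)^\circ$ by
$\cT_\theta$. Let $d_\theta^+$ and $d_\theta^-$ be the tensor products of the
lines $o(\alpha)$ over the pairs $\{\alpha,-\alpha\}$ with
$\theta\alpha=\alpha$ and with $\theta\alpha=-\alpha$, respectively. Then
$$
N^\pm:=\bigoplus_{\theta\in\Theta}\CC[\cT_\theta]\otimes d^\pm_\theta
$$
are $W$-modules, in which $\mu\in X$ multiplies regular functions by
$\mu\circ\sq$.

\begin{proposition}\label{t.iso}
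$M^\circ\otimes\det\cong N^-$.
\end{proposition}

\begin{proof}
The functions $f_{\theta,\lambda}(hg_\theta):=\lambda(h)$, for
$\lambda\in X^\theta$, form a basis of $\CC[\cT_\theta]$. An element
$\mu\in X$ sends $f_{\theta,\lambda}$ to $f_{\theta,\lambda+\mu+\theta\mu}$.
By Lemma~\ref{t.tits}, $s_\alpha$ sends it to $f_{s\theta s,s\lambda}$,
multiplied by $\lambda(m_\alpha)=(-1)^{\langle\alpha,\lambda\rangle}$ if
$\theta\alpha=\alpha$. Comparison with Lemma~\ref{t.basis} gives
$M^\circ\cong N^+$.

The character $\det$ is afforded by the product of the $o(\alpha)$ over all
pairs of roots. If $\theta\alpha\ne\pm\alpha$ then
$o(\alpha)\otimes o(\theta\alpha)$ has the canonical generator
$[\alpha]\otimes[\theta\alpha]$. Hence $d^+_\theta\otimes\det\cong d^-_\theta$,
compatibly with the action of $W_0$.
\end{proof}

Let $\Gamma:=\sq^{-1}(t)$, a finite $W_t$-set. For
$\gamma\in\Gamma\cap\cT_\theta$ let $\ft_\gamma$ be the $(-1)$-eigenspace of
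$\theta$ on the Lie algebra of $\hT$. For $x\in W_t$ fixing $\gamma$ put
$$
\varepsilon_\gamma(x):=(-1)^{\#\{\alpha>0\,|\,\theta\alpha=-\alpha,\ x\alpha<0\}}.
$$
Define polynomials
$$
P_x(r):=\sum_{\gamma\in\Gamma,\ x\gamma=\gamma}\varepsilon_\gamma(x)\det(r-x\,|\,\ft_\gamma),
\qquad
P(r):=\frac1{|W_t|}\sum_{x\in W_t}P_x(r)\sum_ir^i\tr(x\,|\,U^{2i}).
$$

\begin{corollary}\label{t.P1}
$\EP(M^\circ,V_1)=P(1)$.
\end{corollary}

\begin{proof}
By Propositions~\ref{t.KL} and~\ref{t.iso} and Frobenius reciprocity, the
left-hand side is the alternating sum of the dimensions of
$\bigl(\Ext^i_{\CC[\hT]}(N^-,\CC_t)\otimes U\bigr)^{W_t}$. Near a point
$\gamma\in\Gamma$ the map $\sq$ embeds $\cT$ as a submanifold of $\hT$ with
normal space $\ft_\gamma$. The Koszul resolution therefore gives
$$
\Ext^i_{\CC[\hT]}(N^-,\CC_t)\cong\bigoplus_{\gamma\in\Gamma}
\textstyle\bigwedge^i\ft_\gamma\otimes d^-_{\theta(\gamma)},
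$$
where $\gamma\in\cT_{\theta(\gamma)}$. The alternating sum of the traces of $x$
on these spaces is $P_x(1)$.
\end{proof}

\subsection{Counting Points}

Let $R:=\{g\in\hG c\,|\,g^2=tz\}$. The group $Z$ acts on $R$ by conjugation.
There are finitely many orbits, since $t\in A$ has finite order. Each
$g\in R$ commutes with $t$ and induces an automorphism of $Z^\circ$ whose
square is trivial. Note that $\Gamma$ is the set of $\hT$-classes of elements
of $R$ that normalize $\hT$.

Let $\widetilde A$ be the centralizer of $(t,\varphi)$ in
$\hG\rtimes\langle c\rangle$, a finite group. The centralizer of $(t,u)$ in
$\hG\rtimes\langle c\rangle$ is $N_u\rtimes\widetilde A$, where $N_u$ is
connected and unipotent. Put $d:=\dim N_u$. An element of finite order in
$N_u\rtimes\widetilde A$ is $N_u$-conjugate to a unique element of
$\widetilde A$. Hence the $Z$-orbits on
$$
Y:=\{(g,y)\,|\,g\in R,\ y \text{ is $Z$-conjugate to } u,\ gy=yg\}
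$$
correspond to the $A$-orbits on $\Sq(t,\varphi)$. For $g\in\Sq(t,\varphi)$ the
stabilizer of $(g,u)$ in $Z$ is $N_u^g\rtimes Z_A(g)$, where $N_u^g$ is
connected. Put $d(g):=\dim N_u^g$.

\begin{proposition}\label{t.count}
$$
P(r)=\sum_{g\in\Sq(t,\varphi)/A}r^{\,d-d(g)}\dim\rho^{Z_A(g)} .
$$
\end{proposition}

\begin{proof}
The orbits, component groups and Springer modules involved are unchanged
under reduction modulo a large prime. We therefore work over a finite field
$\FF_r$ of large characteristic, with a split Frobenius map $\Fr$. Enlarging
the field, we may assume that $\Fr$ fixes $t$, $u$ and all the elements of
$\widetilde A$, that it acts trivially on $\Pi$ and on $\Gamma$, and that it
acts on $H^{2i}(\cB_t^u)$ as multiplication by $r^i$. Infinitely many $r$
have these properties, so it suffices to prove the identity for them.

For $a\in\Pi$ choose a lift $\dot a\in Z^\Fr$ and put
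$\Fr_a:=\Int(\dot a)\circ\Fr$. Let $\langle\ ,\ \rangle_a$ be the inner product
of Section~\ref{s.prelim} for $(Z^\circ,\Fr_a)$. The tori $T_x$ and the Green
functions $Q_x$ of this group are indexed by the elements $x\in W_t$ with
image $a$, in such a way that $(T_x,\Fr_a)\cong(\hT,x\Fr)$.

Consider a $Z$-orbit $O$ with an $\Fr$-fixed base point. Assume that the
stabilizer of this point has a unipotent identity component, of dimension
$e$, and a component group $D$ on which $\Fr$ acts trivially. Each point of
$O^{\Fr_a}$ determines a conjugacy class of $D$. By Lang's theorem, for every
class function $\psi$ on $D$,
\begin{equation}\label{e.mass}
\frac1{|\Pi|}\sum_{a\in\Pi}\frac1{|(Z^\circ)^{\Fr_a}|}\sum_{y\in O^{\Fr_a}}\psi(y)
=\frac{r^{-e}}{|D|}\sum_{b\in D}\psi(b).
\end{equation}

Define two functions on the unipotent elements of $(Z^\circ)^{\Fr_a}$. The
first is
$$
f_a(y):=\#\{g\in R^{\Fr_a}\,|\,gy=yg\}.
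$$
The second, $\psi_a$, is given by the character of $\rho$ on the $Z$-class of
$u$, and is zero elsewhere. Applying~(\ref{e.mass}) to the orbits on $Y$, we get
\begin{equation}\label{e.first}
\frac1{|\Pi|}\sum_a\langle f_a,\psi_a\rangle_a
=\sum_{g\in\Sq(t,\varphi)/A}r^{-d(g)}\dim\rho^{Z_A(g)} .
\end{equation}

We now compute the same sum using (G1). This is allowed by (G3), since $\rho$
occurs in $H^*(\cB_t^u)$. Let $x\in W_t$ have image $a$. The map $x\Fr_{a'}$
preserves every component of $\cB_t$ if $a'=a$, and no component otherwise.
By (G2), its trace on $H^*(\cB_t^y)$ is $|\Pi|\,Q_x(y)$ in the first case and
$0$ in the second. Applying~(\ref{e.mass}) to the class of $u$, we get
\begin{equation}\label{e.Qpsi}
\langle Q_x,\psi_a\rangle_a=r^{-d}\sum_ir^i\tr(x\,|\,U^{2i}).
\end{equation}
(Other conventions replace $x$ by $x^{-1}$, or $\rho$ by its dual. This is
immaterial, since $P_x=P_{x^{-1}}$ and the right-hand side
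of~(\ref{e.first}) is the same for $\rho$ and its dual.)

Next apply Proposition~\ref{t.lusztig} to $\vartheta=\Int(g)$, sum over
$g\in R^{\Fr_a}$, and replace $g$ by $hgh^{-1}$. This gives
$$
|T_x^{\Fr_a}|\,\langle f_a,Q_x\rangle_a=\sum_g\epsilon_{T_x}\epsilon_{L_g},
$$
where $g$ runs over the elements of $R^{\Fr_a}$ that normalize $T_x$, and
$L_g$ is the centralizer of $(T_x^g)^\circ$ in $Z^\circ$. Transport this sum
to $(\hT,x\Fr)$. The elements $g$ then lie in the classes $\gamma\in\Gamma$
fixed by $x$. Such a class, in $\cT_\theta$ say, is a principal homogeneous
space for the torus $\hT/\hT^\theta$, so it has $\det(r-x\,|\,\ft_\gamma)$
rational points. Since $t\in(\hT^\theta)^\circ$, every root of $\hG$ negated
by $\theta$ is a root of $Z^\circ$. These are exactly the roots of $L_g$, and
so $\epsilon_{T_x}\epsilon_{L_g}=\varepsilon_\gamma(x)$. Therefore
\begin{equation}\label{e.fQ}
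|T_x^{\Fr_a}|\,\langle f_a,Q_x\rangle_a=P_x(r).
\end{equation}
By (G1), (\ref{e.Qpsi}) and (\ref{e.fQ}), the left-hand side
of~(\ref{e.first}) equals $r^{-d}P(r)$.
\end{proof}

Put $r=1$ in Proposition~\ref{t.count}. The right-hand side becomes
$\dim\Hom_A(\CC[\Sq(t,\varphi)],\rho)$, and Theorem~\ref{t.EP} follows from
Corollary~\ref{t.P1}. \qed

\section{A Vanishing Theorem}\label{s.vanish}

Let $G$ be as in Subsection~\ref{s.main}, let $K$ be one of the subgroups
$H_\beta$, and let $\pi$ be a discrete series of $G$, with an invariant
Hermitian norm. Since $E/F$ is unramified, the building $\Delta$ of $K$ is the
fixed point set of the corresponding Galois involution on the building of
$G$. Its (open) simplices are the fixed point sets of the stable facets. For
a simplex $\tau$ of $\Delta$, let $G_\tau^+\subset G$ be the pro-unipotent
radical of the parahoric subgroup of the facet containing $\tau$. Let
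$e_\tau$ be the orthogonal projection of $\pi$ onto the finite dimensional
space $\pi_\tau$ of $G_\tau^+$-fixed vectors. If $\tau'$ is a face of $\tau$,
written $\tau'\le\tau$, then $\pi_\tau\subseteq\pi_{\tau'}$.

Let $C^i(K,\pi)$ be the space of $K$-invariant families of linear forms
$b(\tau)\in\pi_\tau^*$, indexed by the oriented $i$-simplices and odd under
reversal of orientation. Put
$$
(\delta b)(\tau):=\sum_{\tau'}[\tau:\tau']\,b(\tau')|_{\pi_\tau},
$$
where $[\tau:\tau']$ are the incidence numbers. This is a complex of finite
dimensional spaces. It is built from the coefficient system of Schneider and
Stuhler~\cite{SS}, restricted to $\Delta$.

\begin{theorem}\label{t.vanish}
The complex $C^\bullet(K,\pi)$ is exact in positive degrees, and the
restriction map $\Hom_K(\pi,\CC)\to H^0(C^\bullet(K,\pi))$ is surjective.
\end{theorem}

We construct an explicit homotopy. It uses an alternating sum of the
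projections $e_\tau$, as in the work of Meyer and Solleveld~\cite{MS}, but
taken over the whole of $\Delta$.

\begin{lemma}\label{t.L1}
For every $\eta\in\pi$ we have $\sum_\kappa\|e_\kappa\eta\|<\infty$, where
$\kappa$ runs over the simplices of $\Delta$.
\end{lemma}

\begin{proof}
The group $K$ has finitely many orbits on simplices, with compact open
stabilizers. So it suffices to know that the matrix coefficients of $\pi$ are
integrable over $K$. This is known~\cite{GO, BP}, and we recall the reason.
In the Cartan decomposition of $K$, the double coset of a dominant element
$a$ of a maximal split torus has volume $O(\delta(a)^{-1})$, where $\delta$
is the modulus character of a minimal parabolic subgroup of $K$. The modulus
character of the corresponding parabolic subgroup of $G$ takes the value
$\delta(a)^2$. By Casselman's criterion, a matrix coefficient of $\pi$ is thus
bounded on this double coset by $\delta(a)$ times an exponentially decreasing
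function of $a$.
\end{proof}

For simplices $\kappa$ and $\tau$, let $\kappa\circ\tau$ be the simplex that
one enters on moving slightly from a point of $\kappa$ towards a point of
$\tau$. Then $\kappa\le\kappa\circ\tau$, and
$(\kappa\circ\tau')\circ\tau=\kappa\circ\tau$ whenever $\tau'\le\tau$. Also
$G^+_{\kappa\circ\tau}=G_\kappa^+\cdot(G^+_{\kappa\circ\tau}\cap G_\tau^+)$, as
one sees from the root subgroups of an apartment containing $\kappa$ and
$\tau$. Hence
\begin{equation}\label{e.proj}
e_\kappa\eta=e_{\kappa\circ\tau}\eta\qquad(\forall\eta\in\pi_\tau).
\end{equation}

\begin{observation}\label{t.euler}
For all simplices $\nu$ and $\tau$,
$$
\sum_{\kappa\,:\,\kappa\circ\tau=\nu}(-1)^{\dim\kappa}=
\begin{cases}1,&\text{if }\nu=\tau;\\0,&\text{otherwise.}\end{cases}
$$
\end{observation}

Indeed, work in an apartment containing $\nu$ and $\tau$. The sum is empty
unless $\tau$ lies in the affine span of $\nu$. In that case, take the
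barycentric coordinates of a point of $\tau$ with respect to $\nu$. A face
$\kappa$ of $\nu$ occurs exactly when it contains all the vertices whose
coordinate is not positive. If there are no such vertices then $\tau=\nu$
and the sum is $1$. Otherwise they form a nonempty proper subset of the
vertices, and the sum is $0$.

\begin{proof}[Proof of Theorem~\ref{t.vanish}]
Let $D_i$ be the space of families $\xi=(\xi_\kappa)$, indexed by all the
simplices $\kappa$ of $\Delta$, where $\xi_\kappa$ is a simplicial $i$-chain
of the closure of $\kappa$ and the coefficients are uniformly bounded. Let
$\partial$ act componentwise. For $b\in C^i(K,\pi)$, $\xi\in D_i$ and
$\eta\in\pi$ put
$$
\langle b,\xi,\eta\rangle:=\sum_\kappa b(\xi_\kappa)(e_\kappa\eta),
$$
where $b$ is extended linearly to chains. Each term is defined, since
$e_\kappa\eta\in\pi_{\kappa'}$ for all $\kappa'\le\kappa$. The series
converges absolutely by Lemma~\ref{t.L1}, and
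$\langle\delta b,\xi,\eta\rangle=\langle b,\partial\xi,\eta\rangle$ for
$\xi\in D_{i+1}$.

For each simplex $\tau$ define a chain map $p_\tau$ of $D_\bullet$ by
$$
(p_\tau\xi)_\nu:=\sum_{\kappa\circ\tau=\nu}\xi_\kappa .
$$
Then $p_\tau p_{\tau'}=p_\tau$ for $\tau'\le\tau$. By~(\ref{e.proj}),
\begin{equation}\label{e.pinv}
\langle b,p_\tau\xi,\eta\rangle=\langle b,\xi,\eta\rangle\qquad(\forall\eta\in\pi_\tau).
\end{equation}
For an oriented simplex $\tau$, let $\iota(\tau)$ be the family whose only
nonzero component is the chain $\tau$, placed at the index $\tau$. Then
$\partial\iota(\tau)=p_\tau\iota(\partial\tau)$. Let $\zeta\in D_0$ be the
$K$-invariant family in which $\zeta_\kappa$ is $(-1)^{\dim\kappa}$ times the
average of the vertices of $\kappa$.

By induction on $i=\dim\tau$ we define elements $h(\tau)\in D_{i+1}$,
$K$-equivariant and odd under reversal of orientation, such that
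\begin{equation}\label{e.homotopy}
\partial h(\tau)=\begin{cases}
\iota(\tau)-p_\tau\zeta,&\text{if } i=0;\\
\iota(\tau)-p_\tau h(\partial\tau),&\text{if } i>0.
\end{cases}
\end{equation}
For $i=0$, the coefficients of each component of the right-hand side add up
to zero, by Observation~\ref{t.euler}. For $i>0$ the right-hand side is a
cycle. Indeed, by induction and the identity $p_\tau p_{\tau'}=p_\tau$, its
boundary is $p_\tau\zeta-p_\tau\zeta=0$ if $i=1$, and
$p_\tau h(\partial\partial\tau)=0$ if $i>1$. In all cases, fill the component
with index $\kappa$ by the average of its cones over the vertices of
$\kappa$. This operation is equivariant and preserves boundedness, so it
defines $h(\tau)$.

For $b\in C^{i+1}(K,\pi)$ define $hb\in C^i(K,\pi)$ by
$(hb)(\tau)(\eta):=\langle b,h(\tau),\eta\rangle$ for $\eta\in\pi_\tau$.
By~(\ref{e.pinv}) and~(\ref{e.homotopy}), $h\delta+\delta h$ is the identity
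in positive degrees. If $b$ is a $0$-cocycle, the same equations give
$$
b(\tau)(\eta)=\langle b,\zeta,\eta\rangle\qquad(\forall\eta\in\pi_\tau)
$$
for every vertex $\tau$. The right-hand side is a $K$-invariant linear form,
defined on all of $\pi$.
\end{proof}

\section{Proof of Theorem~\ref{t.main}}\label{s.proof-main}

Choose $F$ with residue field $\FF_q$, and $H$ corresponding to $(X,*)$. Let
$\sigma$ be the Galois involution of $G$, and $I$ the $\sigma$-stable Iwahori
subgroup of the fundamental alcove. The Hecke algebra of $(G,I)$ is $\cH_q$.
Let $\pi$ be the discrete series of $G$ with $\pi^I=V_q=V(t,\varphi,\rho)$,
and let $\pi^\vee$ be its contragredient.

\subsection{Part 1}
We first interpret $M_q$ in terms of $G$. The group $G$ acts on
$$
\cX:=\{x\in G\,|\,x\sigma(x)=1\}
$$
by $x\mapsto gx\sigma(g)^{-1}$. The orbits are the spaces $G/H_\beta$. The
stabilizer $K_x$ of $x$ is the fixed group of the involution
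$\sigma_x:=\Int(x)\circ\sigma$. The next lemma is the affine version of a
computation in~\cite{LV}.

\begin{lemma}\label{t.orbits}
The orbits of $I$ on $\cX$ are the sets $\cX\cap IwI$, for $w\in\cI$. Sending
$C_w$ to the characteristic function of $\cX\cap IwI$ gives an isomorphism
$M_q\cong C_c^\infty(\cX)^I$.
\end{lemma}

\begin{proof}
If $\cX$ meets $IwI$ then $w\in\cI$. Conversely, let $w\in\cI$. Lang's theorem
for the maximal compact subgroup of the split torus shows that $w$ has a lift
$n\in\cX$. Each $I$-orbit in $\cX\cap IwI$ contains an element $x\in nI$, and
then also $x=\sigma(x)^{-1}\in In$. So $xn^{-1}$ is a $1$-cocycle for
$\sigma_n$ with values in $I\cap nIn^{-1}$. This is the group of integral
points of a smooth group scheme with connected fibers. By Lang's theorem the
cocycle is trivial, so there is a single orbit.

Let $sw>w$. Record the double coset of $g^{-1}n\sigma(g)$ as $gI$ runs over
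the $q^2+1$ cosets in $I\cup IsI$. If $sw\ne ws^*$, one coset gives $w$ and
the other $q^2$ give $sws^*$. If $sw=ws^*$, then $\sigma_n$ defines an
$\FF_q$-structure on this projective line. Its $q+1$ rational points give $w$,
and the other $q^2-q$ points give $sw$. These counts yield the four formulas
of Definition~\ref{d.module} with $v=q$. The formula for $T_\omega$ is clear.
\end{proof}

By the equivalence between Iwahori-spherical representations and
$\cH_q$-modules~\cite{Bo}, and by Frobenius reciprocity,
\begin{equation}\label{e.hom}
\Hom_{\cH_q}(M_q,V_q)=\Hom_G(C_c^\infty(\cX),\pi)=\bigoplus_\beta\Hom_{H_\beta}(\pi^\vee,\CC).
\end{equation}
An element of this space is a $G$-equivariant family $(\lambda_x)_{x\in\cX}$ of
linear forms on $\pi^\vee$. Put
$$
C^\bullet:=\bigoplus_\beta C^\bullet(H_\beta,\pi^\vee).
$$
By Theorem~\ref{t.vanish}, restriction maps the space~(\ref{e.hom}) onto
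$H^0(C^\bullet)$.

This map is also injective. Let $(\lambda_x)$ be in its kernel. For
$\omega\in\Omega\cap\cI$ and $x\in\cX\cap I\omega I$, the fundamental alcove is
$\sigma_x$-stable. Hence $\lambda_x$ vanishes on $(\pi^\vee)^I$, which means that
the corresponding homomorphism $M_q\to V_q$ kills $C_\omega$. The first and
third formulas of Definition~\ref{d.module} show, by induction on length, that
these $C_\omega$ generate $M_q$. So the homomorphism is zero.

Since $C^\bullet$ is exact in positive degrees, we conclude that
\begin{equation}\label{e.euler}
\dim\Hom_{\cH_q}(M_q,V_q)=\sum_i(-1)^i\dim C^i .
\end{equation}

\subsection{Part 2}
We now identify the right-hand side of~(\ref{e.euler}) with
$\EP(M^\circ,V_1)$.

For $J\subsetneq S$ let $\ff_J$ be the corresponding facet of the fundamental
alcove. Let $W_J$, $\cH_{J,v}$ and $G_J$ be the associated finite Weyl
group, Hecke subalgebra and parahoric subgroup, and let $G_J^+$ be the
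pro-unipotent radical of $G_J$. Let $\Lambda_i$ be the set of pairs
$(J,\omega)$, with $\omega\in\Omega\cap\cI$, such that $\omega*$ preserves
$\ff_J$ and its fixed point set in $\ff_J$ has dimension $i$. Let
$o(J,\omega)$ be the orientation line of this fixed point set. The elements
$C_w$ with $w\in\cI\cap W_J\omega$ span an $\cH_{J,v}$-submodule
$M_v(J,\omega)$ of $M_v$. Put
$$
B^i(v):=\Bigl(\bigoplus_{(J,\omega)\in\Lambda_i}
\Hom_{\cH_{J,v}}\bigl(M_v(J,\omega),V_v\bigr)\otimes o(J,\omega)\Bigr)^{\Omega}.
$$

\medskip

\noindent{\bf Step (1):} $C^i\cong B^i(q)$.

\noindent
An element of $C^i$ is a $G$-equivariant family indexed by the pairs
$(x,\ff)$, where $x\in\cX$ and $\ff$ is a $\sigma_x$-stable facet with an
oriented fixed point set of dimension $i$. Its value at $(x,\ff)$ is a vector
of $\pi$ fixed by the pro-unipotent radical attached to $\ff$.

Let $G'$ be the subgroup generated by the parahoric subgroups, so that
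$G/G'=\Omega$. Each facet is $G'$-conjugate to a unique $\ff_J$, whose
stabilizer in $G'$ is $G_J$. Moreover, $\sigma_x$ preserves $\ff_J$ exactly when
$x\in G_J\omega$ for some $\omega\in\Omega\cap\cI$ such that $\omega*$
preserves $\ff_J$. So the $G'$-equivariant families form the space
$$
\bigoplus_{(J,\omega)\in\Lambda_i}
\Hom_{G_J}\bigl(C^\infty(\cX\cap G_J\omega),\pi^{G_J^+}\bigr)\otimes o(J,\omega).
$$
Since $\pi$ is Iwahori-spherical, every irreducible constituent of
$\pi^{G_J^+}$ has a nonzero $I$-fixed vector~\cite{MP}. We may therefore pass
to $I$-fixed vectors in both arguments. By Lemma~\ref{t.orbits} they become
$M_q(J,\omega)$ and $V_q$. Taking $\Omega$-invariants gives the claim.

\medskip

\noindent{\bf Step (2):} $\dim B^i(q)=\dim B^i(1)$.

\noindent
The algebras $\cH_{J,v}$ are semisimple for $v\ge1$. Hence the direct sum in
the definition of $B^i(v)$ is a continuous family of representations of the
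finite group $\Omega$, of constant dimension. The dimension of its invariants
is therefore constant.

\medskip

\noindent{\bf Step (3):} $\sum_i(-1)^i\dim B^i(1)=\EP(M^\circ,V_1)$.

\noindent
For $w\in\cI$, the facets preserved by $w*$ cut the nonempty affine space
$\Ap^w$ into cells. Let $C_\bullet(\Ap^w)$ be its cellular chain complex. With
$L_w$ as in the proof of Lemma~\ref{t.basis},
$$
P_\bullet:=\bigoplus_{w\in\cI}L_w\otimes C_\bullet(\Ap^w)
$$
is a resolution of $M^\circ$. It is projective, since $W$ permutes the pairs
(element of $\cI$, cell) with finite stabilizers.

Classify these pairs as in Step (1), with $W_\aff$ in place of $G'$. This shows
that $\Hom_W(P_i,V_1)$ is given by the formula for $B^i(1)$, with each
$M_1(J,\omega)$ replaced by its associated graded module from
Observation~\ref{t.gr}. The replacement does not change the dimension, since
the filtration is $\Omega$-equivariant and the groups involved are finite.

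\medskip

By~(\ref{e.euler}) and Steps (1)--(3),
$\dim\Hom_{\cH_q}(M_q,V_q)=\EP(M^\circ,V_1)$. Theorem~\ref{t.main} now follows
from Theorem~\ref{t.EP}. \qed

\begin{proof}[Proof of Corollary~\ref{t.prasad}]
As $\pi$ is unitary, $\pi^\vee$ is its complex conjugate. So $\pi^\vee$ may be
replaced by $\pi$ when taking dimensions in~(\ref{e.hom}). Apply this and
Theorem~\ref{t.main} to $\pi\otimes\chi$, whose parameter is
$(tz,\varphi,\rho)$.
\end{proof}

\section{Remarks and Questions}\label{s.final}

\subsection{Examples}

In types $G_2$, $F_4$ and $E_8$ the element $c$ acts trivially and $z=1$. The
multiplicities are then those of the conjugation action of $A$ on the square
roots of $t$ in $A$. For instance, take the class $E_8(a_7)$ and $t=1$, so that
$A=S_5$ acts on its $26$ involutions. The discrete series indexed by the
partitions $(5)$, $(4,1)$, $(3,2)$, $(2,2,1)$, $(3,1,1)$, $(2,1,1,1)$ have
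multiplicities $3,2,2,1,0,0$. In particular $M_q$ is not in general a Gelfand
model in the literal sense.

In type $G_2$ the theorem can be checked by hand against~(\ref{e.euler}). Let
$m_1,m_2,m_3$ be the dimensions of $\Hom_{W_J}(M_1(J,1),V_1)$ for $J$ of type
$G_2$, $A_2$, $A_1\times A_1$. The Euler characteristic is
$m=m_1+m_2+m_3-2\dim V_1$. There are five discrete series:
$$
\begin{array}{l|c|c|c|c}
\text{parameter}&A&\dim V_1&m_1,m_2,m_3&m\\ \hline
\text{Steinberg}&1&1&1,1,1&1\\
t=1,\ \rho=1&S_3&3&3,2,3&2\\
t=1,\ \dim\rho=2&S_3&1&1,1,1&1\\
t \text{ of order }2&\ZZ_2&3&1,2,3&0\\
t \text{ of order }3&\ZZ_3&2&2,1,2&1
\end{array}
$$
In each row, $m$ is the multiplicity of $\rho$ in the permutation
representation on $\{g\in A\,|\,g^2=t\}$.

\subsection{Beyond the Discrete Series}

The restriction to discrete series cannot simply be dropped. In type
$\widetilde C_2$, consider the one-dimensional module on which the middle
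generator acts by $q^2$ and the two outer generators act by $-1$. The
corresponding Euler characteristic is $1-3+1=-1$, so
Theorem~\ref{t.vanish} fails for this module.

\begin{question}
Determine $\Ext^i_{\cH_q}(M_q,V)$ for all tempered modules $V$.
\end{question}

Theorem~\ref{t.vanish} does not require $\pi$ to be Iwahori-spherical.

\begin{question}
Can generalized Green functions be used to extend Corollary~\ref{t.prasad} to
all unipotent discrete series?
\end{question}

\end{document}
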